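\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\A}{\mathcal{A}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\dq}{/\!\!/}

\title{The Asymptotic Structure of the Homotopy Groups of\\ Suspended Two-Cell Complexes and Other Finite Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we find the asymptotic isomorphism type of the $p$-local homotopy groups of $\Sigma X$, for every prime $p$ and every connected finite complex $X$ whose reduced mod $p$ homology has dimension at least two. For each $r$, the number of $\Z/p^r$-summands of $\pi_{N+1}(\Sigma X)$ is $(C+o(1))\rho^N/N$. Here $\rho$ is read off from the homology of $X$, and $C$ is periodic in $N$ and depends only on the stable homotopy type of $X$. For a two-cell complex with attaching map $f$, we express $C$ through the homotopy groups of the ring spectrum obtained from the sphere by killing $f$. The proof compares a highly connected cover of $\Omega\Sigma X$ with its smash product with $X$. As applications, almost all cyclic summands of the homotopy groups of a mod $2$ Moore space have order $2$, while every $\Z/2^r$ occurs with positive density in those of a suspension of $\CP^2$.
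\end{abstract}

\tableofcontents

\section{Introduction}

Our aim in this paper is to describe the groups $\pi_N(\Sigma(S^n\cup_f e^{n+k+1}))$ for all large $N$.

Two-cell complexes are the first place to ask how an attaching map affects homotopy groups. In low degrees the question is answered by direct computation. Yang, Lei and Wu \cite{YLW} recently extended the computable range, by finding a suspension of $f$ in the third attaching map of the fiber of the pinch map. Such computations give one group at a time, and the groups soon become very large. We show that in high degrees a simple law emerges. It holds for all finite suspensions, so we work in that generality.

Localize at a prime $p$. For a finitely generated $\Z_{(p)}$-module $G$, let $t_r(G)$ be the number of summands $\Z/p^r$ in a cyclic decomposition of $G$. Let $t_\infty(G)$ be the number of summands $\Z_{(p)}$, and let $t(G)$ be the number of all summands. We call $t_1,t_2,\dots,t_\infty$ and $t$ the \emph{counting functions}.

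Let $X$ be a connected finite CW complex, put $v_i=\dim\widetilde H_i(X;\Z/p)$, and assume that $\sum_i v_i\ge2$. Define a real number $\rho>1$ and an integer $d\geq 1$ by
\[
\sum_i v_i\rho^{-i}=1,\qquad d=\gcd\{i\mid v_i\neq0\}.
\]

\begin{thm}[\textbf{Main Theorem}; see Theorem \ref{main}]\label{I1}
For each counting function $\nu$ and each $a\in\Z/d$, the limit
\[
\gamma_a(\nu)=\lim_{m\to\infty}\ \sum_{j\equiv a\bmod d}\nu\bigl(\pi^s_j(X^{\wedge m})\bigr)\,\rho^{-j}
\]
exists and is finite. As $N\to\infty$ with $N\equiv a\bmod d$,
\[
\nu\bigl(\pi_{N+1}(\Sigma X)\bigr)=\bigl(\gamma_a(\nu)+o(1)\bigr)\,\frac{d\,\rho^N}{N}.
\]
Moreover, $\sum_a\gamma_a(t)>0$.
\end{thm}

Thus the stable homotopy type of $X$ determines the unstable homotopy groups of $\Sigma X$ up to $o(\rho^N/N)$ cyclic summands.

For two-cell complexes the limit can be evaluated. Let $f\in\pi_{n+k}(S^n)$ with $n\ge1$ and $k\ge0$; if $k=0$, let the degree of $f$ be divisible by $p$. For $X=C_f=S^n\cup_fe^{n+k+1}$ we have $\rho^{-n}+\rho^{-n-k-1}=1$ and $d=\gcd(n,k+1)$. Let $\Sp\dq f$ be the associative ring spectrum obtained from the sphere by killing the stable class of $f$. It is a Thom spectrum over $\Omega S^{k+2}$; see Subsection \ref{twocell}.

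\begin{thm}[\textbf{Two-cell complexes}; see Theorem \ref{two}]\label{I2}
For each counting function $\nu$, as $N\to\infty$,
\[
\nu\bigl(\pi_{N+1}(\Sigma C_f)\bigr)=\Bigl((1-\rho^{-k-1})\sum_{j\equiv N\bmod d}\nu\bigl(\pi_j(\Sp\dq f)\bigr)\rho^{-j}+o(1)\Bigr)\frac{d\,\rho^N}{N}.
\]
\end{thm}

Say that $\Z/p^r$ has \emph{positive density} in $\pi_*(\Sigma X)$ if $\gamma_a(t_r)>0$ for some $a$. For $X=C_f$, this happens exactly when $\Z/p^r$ is a summand of $\pi_*(\Sp\dq f)$.

\begin{thm}[\textbf{Applications}; see Theorems \ref{torsion} and \ref{allr}]\label{I3}\leavevmode
\begin{itemize}
\item[\rm(1)] Suppose that $H_*(X;\Z_{(p)})$ has a summand $\Z/p^s$. Then, among the cyclic summands of $\pi_N(\Sigma X)$, the proportion having order at most $p^s$ tends to $1$.
\item[\rm(2)] Suppose that $p$ is odd and $k\ge1$, or that $p=2$ and $f$ is stably the Hopf map $\eta$. Then every $\Z/p^r$ has positive density in $\pi_*(\Sigma C_f)$.
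\end{itemize}
\end{thm}

The formula also applies with more cells. Let $X(h)$ be Ravenel's Thom spectrum over $\Omega SU(h)$.

\begin{thm}[\textbf{A computational template}; see Theorem \ref{cp}]\label{I4}
Let $X=\Sigma^s\CP^h$ with $s\ge0$ and $h\ge2$. Then
\[
\gamma_a(\nu)=\prod_{i=1}^{h-1}(1-\rho^{-2i})\sum_{j\equiv a\bmod d}\nu\bigl(\pi_jX(h)\bigr)\rho^{-j}.
\]
\end{thm}

\begin{rem}[\textbf{Earlier work}]
Henn \cite{Henn}, Iriye \cite{Iriye} and Burklund--Senger \cite[Appendix A]{Bur} showed that the mod $p$ homotopy and the mod $p$ loop space homology have the same exponential growth rate. Huang and Wu \cite{HW} called a space $\Z/p^r$-hyperbolic if the number of its $\Z/p^r$-summands grows exponentially, and they proved this for Moore spaces and certain $r$. Further lower bounds are due to Boyde \cite{Boy} and Boyde--Huang \cite{BH}. The rational problem was studied by F\'elix, Halperin and Thomas \cite{FHT}.

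Stable homotopy groups are known to occur as summands of unstable ones, by the decompositions of Hilton \cite{Hil}, Cohen--Moore--Neisendorfer \cite{CMN}, Beben--Wu \cite{BW} and Chen--Wu \cite{CW}. For a wedge of spheres, Theorem \ref{I1} is what Hilton's theorem suggests. We know of no earlier asymptotic equivalence for the torsion in the homotopy groups of a general suspension, and our proof uses no product decomposition.

Huang and Theriault \cite[Conjecture 1.6]{HT} conjectured that a rationally hyperbolic finite complex is $\Z/p^r$-hyperbolic for all $p$ and $r$. Theorem \ref{I3}(2) confirms this in a sharp form for suspended two-cell complexes at odd primes, and for the suspensions of $\CP^2$ at all primes.
\end{rem}

\begin{rem}[\textbf{Scope of the results}]
There is no condition on the prime or on the cup products of $X$. On the other hand, we give no rate for the term $o(1)$, so no individual group is computed. The theorems also say nothing about summands of density zero. For instance, a mod $2$ Moore space has exponentially many $\Z/4$- and $\Z/8$-summands \cite{HW}. They have density zero by Theorem \ref{I3}(1), and we do not decide whether this space has a homotopy exponent.
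\end{rem}

The next theorem supplies the unstable input for the main theorem. It is a numerical counterpart, in all high degrees, of the recurrence of $f$ observed in \cite{YLW}. We write $|G|$ for the length of a finite $\Z_{(p)}$-module $G$.

\begin{thm}[see Theorem \ref{period}]\label{I5}
For every finite spectrum $Z$ with finite homotopy groups,
\[
|\pi_N(\Omega\Sigma X;Z\wedge X)|=|\pi_N(\Omega\Sigma X;Z)|+O(\rho^N/N^2).
\]
\end{thm}

\section{Conventions}

\subsection{Spaces, spectra and cell structures}
Simply connected spaces, loop spaces and spectra are localized at $p$. Homology and cohomology have coefficients in $\Z/p$ unless others are shown, and $\A$ is the Steenrod algebra. In a smash product with a spectrum, a space stands for its suspension spectrum.

A bounded below spectrum $A$ of finite type is given a minimal cell structure, with $\dim H_jA$ cells in dimension $j$. We call $A^{[a,b]}=\sk_bA/\sk_{a-1}A$ a \emph{window} of $A$. Its homology is that of $A$ in degrees $a,\dots,b$, and zero elsewhere.

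\subsection{Coefficients}
A sequence is \emph{subexponential} if it is $O(C^j)$ for every $C>1$. A \emph{test spectrum} is a finite spectrum $Z$ with finite homotopy groups, such as the Moore spectrum $\Sp/p^r$. Let $DZ$ be its Spanier--Whitehead dual. For large $j$ we regard $\Sigma^jDZ$ as a space, and we put $\pi_j(Y;Z)=[\Sigma^jDZ,Y]$ for a space $Y$.

\subsection{The complex $X$}
The complex $X$ and the numbers $v_i$, $\rho$, $d$ are fixed as in the introduction. We write
\[
Y=\Omega\Sigma X,\qquad V=\widetilde H_*X,\qquad \chi(z)=\sum_iv_iz^i,\qquad \tau=\rho^{-1},\qquad g(N)=\frac{d\,\rho^N}{N}.
\]
Thus $\chi(\tau)=1$. Implied constants may depend on $X$, on $p$ and on the test spectrum in use.

\section{Preliminary homology theory}

In this section, Hopf algebras are connected, graded and of finite type over $\Z/p$. Our reference for them is \cite{MM}.

\subsection{Counting the generators of a Hopf algebra}
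Put $\phi_j(z)=1+z^j$ if $p$ and $j$ are both odd, and $\phi_j(z)=(1-z^{pj})/(1-z^j)$ otherwise. By Borel's structure theorem, the Poincar\'e series of a commutative or cocommutative Hopf algebra $G$ is
\[
\prod_{j\ge1}\phi_j(z)^{\ell_j(G)}
\]
for unique integers $\ell_j(G)\ge0$. We put $\ell_{\le j}=\ell_1+\dots+\ell_j$. For a connected loop space $B$, we write $\ell_j(B)$ for $\ell_j(H_*B)$.

\begin{lem}\label{ell}
Let $G$ be a cocommutative Hopf algebra, with space of primitives $PG$.
\begin{itemize}
\item[\rm(1)] We have $\dim P_jG\le\ell_j(G)\le\dim G_j$. If $G_1=\dots=G_{q-1}=0$, then equality holds for $0<j<2q$.
\item[\rm(2)] Let $J$ be the left ideal generated by $G_1,\dots,G_q$. Then $\dim(G/J)_j\le\ell_j(G)$ for $0<j\le2q$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The space $PG$ is dual to the indecomposables of the dual algebra, and each Borel generator of degree $j$ contributes a factor $\phi_j$. The second inequality is clear. Under the connectivity hypothesis, every element of degree $0<j<2q$ is primitive.

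(2) The subalgebra $G'$ generated by $G_1,\dots,G_q$ is a sub-Hopf algebra, so $G$ is free over it. Hence $G/J$ has Poincar\'e series $\prod_j\phi_j^{\ell_j(G)-\ell_j(G')}$. The exponents vanish for $j\le q$. So the coefficient of $z^j$ is $\ell_j(G)-\ell_j(G')$ for $0<j\le2q$.
\end{proof}

\subsection{Looped fibrations}
The following lemma is contained in Browder's analysis of differential Hopf algebras \cite{Bro}. We include the argument.

\begin{lem}\label{browder}
Let $G$ be a commutative differential Hopf algebra whose differential has degree $\pm1$. Then $\ell_{\le j}(HG)\le\ell_{\le j}(G)$ for all $j$.
\end{lem}

\begin{proof}
Call a commutative Hopf algebra \emph{truncated} if all $p$-th powers of elements of positive degree vanish. A Hopf algebra is primitively generated if and only if its dual is truncated \cite[Proposition 4.20]{MM}. So both properties pass to homology. Note also that $\ell_j$ depends only on the Poincar\'e series.

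First let $G$ be truncated and primitively generated. Then $G$ is the free commutative algebra on $PG$ modulo $p$-th powers. Split the complex $PG$ into one-dimensional complexes and two-dimensional acyclic ones; then $G$ splits as a tensor product. A factor on an acyclic pair $x,y$ has homology the exterior algebra on $xy^{p-1}$, where $y$ is the generator of even degree if $p$ is odd. Thus two generators are replaced by one of higher degree, and the inequality holds.

Next let $G$ be truncated. Filter it by the powers of its augmentation ideal. All pages of the resulting spectral sequence are truncated and primitively generated, and they stabilize in each degree. So the inequality holds for $G$. By duality it holds for every primitively generated differential Hopf algebra.

For general $G$ use the same filtration. All pages are now primitively generated, so the previous case applies to each of them.
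\end{proof}

\begin{lem}\label{fib}\leavevmode
\begin{itemize}
\item[\rm(1)] If $B'\to B\to B''$ is obtained by looping a fibration of simply connected spaces of finite type, then $\ell_{\le j}(B)\le\ell_{\le j}(B')+\ell_{\le j}(B'')$.
\item[\rm(2)] If $B$ is a connected loop space of finite type, then $\ell_{\le j}(B)\le\dim\A_{\le j}\cdot\sum_{i\le j}t(\pi_iB)$.
\end{itemize}
\end{lem}

\begin{proof}
For (1), apply Lemma \ref{browder} to the pages of the cohomology Serre spectral sequence. It is a spectral sequence of Hopf algebras starting from $H^*B''\otimes H^*B'$. For a cyclic module $\pi$, the Cartan--Serre computation gives $\ell_{\le j}(K(\pi,i))\le\dim\A_{\le j}$, since the generators and their iterated $p$-th powers are indexed by distinct admissible monomials. Now (2) follows from (1) and the Postnikov tower.
\end{proof}

\subsection{The homology of $\Omega\Sigma X$}
By the Bott--Samelson theorem, $H_*Y$ is the tensor algebra $T(V)$. The elements of $V$ need not be primitive. However, the powers of the augmentation ideal have as associated graded Hopf algebra $\gr H_*Y=T(V)$ with $V$ primitive. Let $\overline P$ be the space of primitives of $\gr H_*Y$. From now on, $\ell_j$ means $\ell_j(Y)$.

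\begin{lem}\label{witt}\leavevmode
\begin{itemize}
\item[\rm(1)] We have $\dim H_jY\le\rho^j$, and $\ell_j=0$ unless $d\mid j$. There is $\theta<\rho$ such that $\ell_j=g(j)+O(\theta^j)$ for $d\mid j$.
\item[\rm(2)] We have $\dim\overline P_j\le\ell_j$ and $\dim(\overline P/[V,\overline P])_j=O(\rho^{j/2})$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The Poincar\'e series of $H_*Y$ is $1/(1-\chi(z))$. The first assertion follows by induction from $\chi(\tau)=1$, and the second is clear. The roots of $1-\chi(z)$ of modulus at most $\tau$ are the $d$ solutions of $z^d=\tau^d$, and they are simple. So for $d\mid j$, the coefficient of $z^j$ in $-\log(1-\chi(z))$ is $g(j)+O(\theta^j)$ with $\rho^{1/2}\le\theta<\rho$. The coefficient of $z^j$ in $\sum_i\ell_i\log\phi_i(z)$ is $\ell_j+O(\ell_{\le j/2})=\ell_j+O(\rho^{j/2})$. The two series are equal.

(2) The first assertion is Lemma \ref{ell}(1). The space $\overline P$ is the restricted Lie algebra generated by $V$. Hence it is spanned by $V$, by $[V,\overline P]$, and by iterated $p$-th powers of the elements of a homogeneous basis. In degree $j$ there are $O(\rho^{j/2})$ such powers.
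\end{proof}

\section{Preliminary homotopy theory}

\subsection{Stable estimates}

\begin{lem}\label{stable}\leavevmode
\begin{itemize}
\item[\rm(1)] The sequence $\dim\A_{\le j}$ is subexponential. So is $|\pi_jZ|$ for each test spectrum $Z$.
\item[\rm(2)] Let $U$ be a bounded below spectrum with finite homotopy groups, and let $A$ be bounded below and of finite type. Then
\[
|\pi_N(U\wedge A)|\le\sum_j\dim H_jA\cdot|\pi_{N-j}U|.
\]
\end{itemize}
\end{lem}

\begin{proof}
Milnor's description of the dual of $\A$ has $O(\log j)$ generators of degree at most $j$. The May $E_1$-term for $\Sp/p$ is spanned, in stems at most $j$, by monomials in $O((\log j)^2)$ generators of positive stem. So both have size at most $\exp(O((\log j)^3))$ in this range; the latter estimate is Burklund's \cite{Bur}. A test spectrum is a retract of a spectrum built from finitely many suspensions of $\Sp/p$. This proves (1). For (2), filter $A$ by its skeletons.
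\end{proof}

\subsection{A limiting length}
Let $U$ be bounded below, with $|\pi_jU|$ finite and subexponential. Define
\[
\Pi(U)=\sum_{j\equiv0\bmod d}\tau^j\,|\pi_jU|.
\]
Suppose that the homology of $A$ has subexponential growth and lies in degrees divisible by $d$. Writing $P_A(z)$ for its Poincar\'e series, Lemma \ref{stable}(2) gives
\begin{equation}\label{Pi}
\Pi(U\wedge A)\le P_A(\tau)\,\Pi(U).
\end{equation}
In particular $\Pi(U\wedge X)\le\Pi(U)$. So for a test spectrum $Z$ we may define
\[
c(Z)=\lim_{m\to\infty}\Pi(Z\wedge X^{\wedge m}),
\]
the limit of a nonincreasing sequence. Clearly
\begin{equation}\label{cprop}
c(Z)\le\Pi(Z),\qquad c(Z\wedge X)=c(Z),\qquad c(\Sigma^dZ)=\tau^dc(Z).
\end{equation}
In particular $c(\Sigma^iZ)=O(\tau^i)$. Also, $c$ is additive on wedges, and $c(Z)\le c(Z')+c(Z'')$ for a cofiber sequence $Z'\to Z\to Z''$. It is a graded version of a rank function in the sense of Chuang and Lazarev \cite{CL}.

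\subsection{Tight spectra}
For a finite spectrum $A$ and a test spectrum $Z$, put
\[
\Delta_Z(A)=\sum_i\dim H_iA\cdot c(\Sigma^iZ)-c(Z\wedge A).
\]
Induction on the cells gives $\Delta_Z(A)\ge0$. We call $A$ \emph{tight} if $\Delta_Z(A)=0$ for all $Z$. This means that $c$ cannot distinguish $A$ from a wedge of spheres with the same homology.

\begin{lem}\label{tight}\leavevmode
\begin{itemize}
\item[\rm(1)] For a cofiber sequence $A\xrightarrow{u}A'\to A''$ of finite spectra,
\[
\Delta_Z(A)+\Delta_Z(A'')\le\Delta_Z(A')+\sum_i\dim\Ker H_i(u)\cdot\bigl(c(\Sigma^iZ)+c(\Sigma^{i+1}Z)\bigr).
\]
\item[\rm(2)] Let $A'$ be tight. A finite spectrum is tight if it has a map to $A'$ that is injective in homology, or a map from $A'$ that is surjective in homology.
\item[\rm(3)] Every $X^{\wedge m}$ with $m\geq0$ is tight. Suspensions, desuspensions, finite wedges, wedge summands and windows of tight spectra are tight.
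\end{itemize}
\end{lem}

\begin{proof}
We have $c(Z\wedge A')\le c(Z\wedge A)+c(Z\wedge A'')$ and
\[
\dim H_iA+\dim H_iA''=\dim H_iA'+\dim\Ker H_i(u)+\dim\Ker H_{i-1}(u).
\]
This gives (1), and (2) is the case in which $u$ is injective in homology. By (\ref{cprop}), $\Delta_Z(X^{\wedge m})=\chi(\tau)^mc(Z)-c(Z)=0$. The rest of (3) follows from the definition and from (2).
\end{proof}

\section{The homology of the connected covers}

\subsection{Comparison with the primitives}
For $q\ge2$, let $F_q$ be the $q$-connected cover of $\Sigma X$. Then $Y_q=\Omega F_q$ is the $(q-1)$-connected cover of $Y$, and there is a fiber sequence
\[
Y_q\longrightarrow Y\longrightarrow B_q\stackrel{\partial}{\longrightarrow}F_q\longrightarrow\Sigma X.
\]
Here $B_q$ is a loop space with homotopy groups $\pi_iY$ for $i<q$, and no others. Put $\beta_q=\ell_{\le2q}(B_q)$.

\begin{lem}\label{cover}
Consider the map $\widetilde H_*Y_q\to H_*Y$ in degrees less than $2q$. Its kernel has total dimension at most $\beta_q$. Its image $W$ consists of primitives, and $\dim W\ge\ell_{\le2q-1}-2\beta_q$.
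\end{lem}

\begin{proof}
The map $\partial$ is an orbit map for the action of $B_q$ on $F_q$. So $\partial_*$ is a map of $H_*B_q$-modules, and it vanishes in degrees $1,\dots,q$. Let $0<j<2q$. By Lemma \ref{ell}(2), the kernel of $\partial^*$ on $H^{j+1}F_q$ has codimension at most $\ell_{j+1}(B_q)$.

Let $u\colon F_q\to K(\Z/p,j+1)$ lie in this kernel. A null-homotopy of $u\partial$ gives a map from the homotopy fiber $Y$ of $\partial$ to $K(\Z/p,j)$, whose restriction to $Y_q$ is $\pm\Omega u$. The suspension $H^{j+1}F_q\to H^jY_q$ is an isomorphism in our range. Hence the image of $H^jY\to H^jY_q$ has codimension at most $\ell_{j+1}(B_q)$. Dualizing and summing over $j$ gives the first assertion.

By Lemma \ref{ell}(1), the space $\widetilde H_{<2q}Y_q$ is primitive and has dimension $\ell_{\le2q-1}(Y_q)$. By Lemma \ref{fib}(1), this is at least $\ell_{\le2q-1}-\beta_q$. The second assertion follows.
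\end{proof}

The next bound is a weak form of the theorem of Burklund and Senger \cite[Appendix A]{Bur}. It follows quickly from Lemma \ref{cover}.

\begin{lem}\label{apriori}
We have $\beta_q=O(\rho^{1.1q})$.
\end{lem}

\begin{proof}
Put $M(j)=\sum_{i\le j}t(\pi_iY)$. By Lemma \ref{fib}(2), $\beta_q\le\dim\A_{\le2q}\cdot M(q-1)$. So it suffices to show that $M(j)=O(\rho^{1.05j})$.

Take $q=\lceil j/2\rceil+1$. For $q\le i\le j$, the Freudenthal theorem gives $t(\pi_iY)\le|\pi_i(\Sp/p\wedge Y_q)|$. By Lemma \ref{cover}, $\dim\widetilde H_{\le j}Y_q\le\dim H_{\le j}Y+\beta_q$. Lemma \ref{stable} now gives
\[
M(j)\le\sigma(j)\bigl(\rho^j+M(\lceil j/2\rceil)\bigr)
\]
with $\sigma$ subexponential. For large $j$ we have $\sigma(j)(\rho^j+\rho^{1.05\lceil j/2\rceil})\le\rho^{1.05j}$. The claim follows by induction.
\end{proof}

\subsection{A stable model near degree $N$}
For large $N$, put
\[
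q=\lceil2N/3\rceil,\qquad E=E_N=\Sigma^\infty Y_q.
\]
Call a quantity \emph{small} if it is $O(\rho^{3N/4})$. By Lemma \ref{apriori}, $\beta_q$ is small.

\begin{pro}\label{model}
The following assertions hold, uniformly for $0<j<2q$.
\begin{itemize}
\item[\rm(1)] If $Z$ is a test spectrum, $N$ is large and $|j-N|\le N/4$, then $\pi_j(Y;Z)\cong\pi_j(Z\wedge E)$.
\item[\rm(2)] The kernel of $H_jE\to H_jY$ has small dimension, and $\dim H_jE-\ell_j$ is small.
\item[\rm(3)] There is a map $\alpha\colon X\wedge E\to E$ whose cofiber $Q$ is $(q-1)$-connected and satisfies
\[
\dim H_jQ=O(\rho^j/j^2)+O(\rho^{3N/4}).
\]
\end{itemize}
\end{pro}

\begin{proof}
(1) The cells of $\Sigma^jDZ$ have dimensions between $q+1$ and $2q-2$. So we may replace $Y$ by $Y_q$ and apply the Freudenthal theorem.

(2) This follows from Lemma \ref{cover}, because $\dim W_j\le\ell_j$ in each degree.

(3) Replace $Y$ by a topological group. The conjugation map $X\times Y_q\to Y$, $(x,y)\mapsto xyx^{-1}$, factors through $X_+\wedge Y_q$. This space is $(q-1)$-connected, so the map lifts to $Y_q$. Let $\alpha$ be the restriction of the stabilized lift to the summand $X\wedge E$ of $X_+\wedge E$.

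Let $I$ be the augmentation ideal of $H_*Y$, and let $S$ be the antipode. After mapping to $H_*Y$, the homomorphism $\alpha_*$ becomes the adjoint action
\[
v\otimes y\longmapsto\sum\pm v'\,y\,S(v''),
\]
where $\sum v'\otimes v''$ is the coproduct of $v\in V$. We have $S(v)\equiv-v$ modulo $I^2$. So for $y\in I^s$, this element is congruent to $[v,y]$ modulo $I^{s+2}$.

We now work in degrees less than $2q$. Let $W'\subseteq W$ be the image of $\operatorname{Im}\alpha_*$ in $H_*Y$. The congruence above gives
\[
[V,\gr W]\subseteq\gr W'\subseteq\gr W\subseteq\overline P.
\]
By Lemmas \ref{cover} and \ref{witt}(2), $\gr W$ has small codimension in $\overline P$. Hence $[V,\gr W]$ has small codimension in $[V,\overline P]$. The latter has codimension $O(\rho^q)$ in $\overline P$, again by Lemma \ref{witt}(2). So $W/W'$ has small dimension. By (2), so does the cokernel of $\alpha_*$.

It follows from (2) that the dimension of $\Ker H_j(\alpha)$ differs by a small quantity from $\sum_iv_i\ell_{j-i}-\ell_j$. Since $\sum_iv_i\tau^i=1$, Lemma \ref{witt}(1) shows that this number is $O(\rho^j/j^2)$.
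\end{proof}

\begin{thm}\label{period}
For each test spectrum $Z$, we have $|\pi_N(Y;Z\wedge X)|=|\pi_N(Y;Z)|+O(\rho^N/N^2)$.
\end{thm}

\begin{proof}
By Proposition \ref{model}(1), the two lengths differ by at most $|\pi_N(Z\wedge Q)|+|\pi_{N+1}(Z\wedge Q)|$. Apply Lemma \ref{stable}(2). Only cells of $Q$ in dimensions $q\le j\le N+O(1)$ contribute, and for these $1/j^2=O(1/N^2)$. The sum $\sum_s\tau^s|\pi_sZ|$ converges, and $\sum_{s\le N}|\pi_sZ|$ is subexponential. So Proposition \ref{model}(3) gives the result.
\end{proof}

\section{Proof of the main theorem}

\subsection{A table of notation}
In Subsections \ref{up} and \ref{low}, $Z$ is a test spectrum and $N$ tends to infinity through multiples of $d$.

\begin{center}
\begin{tabular}{ll}
\hline
Symbol & Description\\ \hline
$g(N)$ & $d\rho^N/N$\\
$E$ & the spectrum $\Sigma^\infty Y_q$, where $q=\lceil 2N/3\rceil$\\
$\Pi(Z)$ & $\sum_{j\equiv0\bmod d}\tau^j|\pi_jZ|$\\
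$c(Z)$ & $\lim_m\Pi(Z\wedge X^{\wedge m})$\\
$b_N(Z)$ & $|\pi_N(Y;Z)|/g(N)$\\
$\delta_N$ & $c(Z)-b_N(Z)$\\ \hline
\end{tabular}
\end{center}

We shall prove that $\delta_N\to0$.

\subsection{The upper bound}\label{up}

\begin{lem}\label{upper}\leavevmode
\begin{itemize}
\item[\rm(1)] $\delta_N\ge-o(1)$.
\item[\rm(2)] $\delta_N\ge\sum_iv_i\tau^i\,\delta_{N-i}-o(1)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) By Lemma \ref{stable} and Proposition \ref{model},
\[
b_N(Z)\le\sum_{s\le N-q}\frac{\ell_{N-s}}{g(N)}\,|\pi_sZ|+o(1).
\]
In this sum, $\ell_{N-s}/g(N)=O(\tau^s)$ uniformly. For fixed $s$, the ratio tends to $\tau^s$ if $d\mid s$, and it is zero otherwise. So $\limsup b_N(Z)\le\Pi(Z)$ by dominated convergence. Apply this to $Z\wedge X^{\wedge m}$, and use Theorem \ref{period} $m$ times. We obtain
\[
\limsup_Nb_N(Z)=\limsup_Nb_N(Z\wedge X^{\wedge m})\le\Pi(Z\wedge X^{\wedge m}).
\]
Now let $m\to\infty$.

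(2) Lemma \ref{stable}(2), with $U=Z\wedge E$ and $A=X$, gives $|\pi_N(Y;Z\wedge X)|\le\sum_iv_i|\pi_{N-i}(Y;Z)|$. The $b_N(Z)$ are bounded by (1), and $g(N-i)/g(N)\to\tau^i$. So Theorem \ref{period} gives $b_N(Z)\le\sum_iv_i\tau^ib_{N-i}(Z)+o(1)$. Subtract this from the identity $c(Z)=\sum_iv_i\tau^ic(Z)$.
\end{proof}

\subsection{The lower bound}\label{low}

\begin{lem}\label{lower}
There is a constant $C_Z$ such that, for every fixed $w\ge0$,
\[
\limsup_{N}\sum_{0\le j\le w,\ d\mid j}\delta_{N+j}\le C_Z.
\]
\end{lem}

\begin{proof}
Let $\Lambda=\{N,N+1,\dots,N+w\}$, let $\Lambda_d$ be the set of multiples of $d$ in $\Lambda$, and put $A=E^{[N,N+w]}$. We estimate $\Pi(Z\wedge A)$ from both sides.

The James splitting gives $\Sigma^\infty Y\simeq\bigvee_{m\ge1}X^{\wedge m}$. So the window $A'=(\Sigma^\infty Y)^{[N,N+w]}$ is tight, by Lemma \ref{tight}(3). A cellular approximation of $E\to\Sigma^\infty Y$ induces a map $A\to A'$. Its kernel in homology has small dimension, by Proposition \ref{model}(2). Lemma \ref{tight}(1) therefore gives
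\[
\Delta_Z(A)=O(\rho^{3N/4}\tau^N)=o(1/N).
\]
For $i\in\Lambda_d$ we have $\tau^i\dim H_iE=d/N+o(1/N)$. For the other $i\in\Lambda$, this quantity is $o(1/N)$. Hence
\begin{equation}\label{e1}
\Pi(Z\wedge A)\ge c(Z\wedge A)=\frac dN\sum_{i\in\Lambda_d}c(Z)+o(1/N).
\end{equation}

For the other side, the cofiber sequences defining $A$ give
\[
|\pi_i(Z\wedge A)|\le|\pi_i(Z\wedge E)|+|\pi_{i-1}(Z\wedge\sk_{N-1}E)|+|\pi_{i+1}(Z\wedge E/\sk_{N+w}E)|.
\]
For $i\in\Lambda$, we bound the last two terms by Lemma \ref{stable}(2). For $i\notin\Lambda$, we apply that lemma directly to $Z\wedge A$. Put $z_s=|\pi_{s-1}Z|+|\pi_sZ|+|\pi_{s+1}Z|$. Then
\[
\Pi(Z\wedge A)\le\sum_{i\in\Lambda_d}\tau^i|\pi_i(Y;Z)|+\sum_{(i,j)}\tau^i\dim H_jE\cdot z_{i-j},
\]
where the last sum is over the pairs with exactly one of $i,j$ in $\Lambda$.

A nonzero term of that sum has $q\le j\le N+w+O(1)$. In this range, $\dim H_jE$ is at most $C\rho^j/N$ plus a small quantity, where $C$ does not depend on $w$. The small quantities contribute $o(1/N)$ in total, because one of $i,j$ lies in $\Lambda$ and $z_s$ is subexponential. For each $s$ there are at most $2|s|$ pairs with $i-j=s$. Therefore
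\begin{equation}\label{e2}
\Pi(Z\wedge A)\le\frac dN\sum_{i\in\Lambda_d}b_i(Z)+\frac{2C}N\sum_s|s|\,\tau^sz_s+o(1/N).
\end{equation}
The series in $s$ converges and does not depend on $w$. Comparing (\ref{e1}) with (\ref{e2}) proves the lemma.
\end{proof}

\begin{pro}\label{limit}
For each test spectrum $Z$, we have $b_N(Z)\to c(Z)$.
\end{pro}

\begin{proof}
Define $u_j\ge0$ by $\sum_ju_jz^j=1/(1-\chi(\tau z))$. Thus $u_0=1$ and $u_j=\sum_{i\le j}v_i\tau^iu_{j-i}$ for $j>0$, and $u_j=0$ unless $d\mid j$. Since $\chi(\tau)=1$, the series $\sum_ju_j$ diverges.

We claim that $\delta_{N+j}\ge u_j\delta_N-o(1)$ for each fixed $j\ge0$ divisible by $d$. This follows by induction on $j$ from Lemma \ref{upper}(2), where the terms with $i>j$ are discarded using Lemma \ref{upper}(1). Lemma \ref{lower} now gives
\[
\Bigl(\sum_{j\le w}u_j\Bigr)\limsup_N\delta_N\le C_Z
\]
for every $w$. Hence $\limsup\delta_N\le0$, and Lemma \ref{upper}(1) completes the proof.
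\end{proof}

\subsection{From lengths to summands}
For $a\in\Z/d$, put $\Pi_a(U)=\sum_{j\equiv a}\tau^j|\pi_jU|$ and $c_a(Z)=\lim_m\Pi_a(Z\wedge X^{\wedge m})$. Applying Proposition \ref{limit} to the desuspensions of $Z$, we obtain
\begin{equation}\label{allres}
|\pi_N(Y;Z)|=(c_a(Z)+o(1))\,g(N)\qquad(N\equiv a\bmod d).
\end{equation}

\begin{thm}\label{main}
For each counting function $\nu$ and each $a\in\Z/d$, the limit $\gamma_a(\nu)$ exists and is finite, and
\[
\nu(\pi_{N+1}(\Sigma X))=(\gamma_a(\nu)+o(1))\,g(N)\qquad(N\equiv a\bmod d).
\]
Moreover, $\sum_a\gamma_a(t)>0$.
\end{thm}

\begin{proof}
First let $\nu=t_\infty$. Let $\chi_\Q$ be the Poincar\'e polynomial of $\widetilde H_*(X;\Q)$. The rational homotopy of $Y$ is the free graded Lie algebra on this space. If the homology of $X$ has no $p$-torsion, then $\chi_\Q=\chi$. In this case $\gamma_a(t_\infty)$ is $1$ for $a=0$ and $0$ otherwise, and the formula follows as in Lemma \ref{witt}(1). If there is $p$-torsion, then $\chi_\Q(\tau)<1$. In this case $\gamma_a(t_\infty)=0$, and $t_\infty(\pi_NY)$ has exponential growth rate less than $\rho$.

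For a spectrum $A$ of finite type, put $m_r(j)=|\pi_j(\Sp/p^r\wedge A)|$, so that $m_0(j)=0$. The universal coefficient sequence gives
\begin{equation}\label{uct}
\begin{aligned}
t_r(\pi_jA)+t_r(\pi_{j-1}A)&=2m_r(j)-m_{r-1}(j)-m_{r+1}(j),\\
t(\pi_jA)+t(\pi_{j-1}A)&=m_1(j)+t_\infty(\pi_{j-1}A).
\end{aligned}
\end{equation}
The same identities hold for $Y$ in large degrees. Let $\nu$ be $t$, or $t_r$ with $r$ finite, and put
\[
\xi_a^{(m)}=\sum_{j\equiv a}\tau^j\nu(\pi^s_jX^{\wedge m}),\qquad x_N=\nu(\pi_NY)/g(N).
\]
By (\ref{uct}), $\xi_a^{(m)}+\tau\xi_{a-1}^{(m)}$ has a limit $y_a$ as $m\to\infty$. Since $\tau<1$, the operator $\xi\mapsto(\xi_a+\tau\xi_{a-1})_a$ on $\mathbb R^{\Z/d}$ is invertible. So the limits $\gamma_a=\gamma_a(\nu)$ exist, and $\gamma_a+\tau\gamma_{a-1}=y_a$.

By (\ref{allres}) and (\ref{uct}), the sequence $x_N$ is bounded and $x_N+\tau x_{N-1}-y_N\to0$, where subscripts of $y$ and $\gamma$ are read modulo $d$. Hence $\limsup|x_N-\gamma_N|\le\tau\limsup|x_N-\gamma_N|$. So $x_N-\gamma_N\to0$.

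Finally, let $Z=\Sp/p\wedge X^{\wedge m}$. Its Postnikov tower gives $\dim H_jZ\le\sum_i|\pi_iZ|\dim\A_{j-i}$. Multiply by $\tau^j$, sum over $j$, and use (\ref{uct}). We find
\[
1+\tau\le\Bigl(\sum_j\tau^j\dim\A_j\Bigr)\sum_a\Pi_a(Z)\le\Bigl(\sum_j\tau^j\dim\A_j\Bigr)(1+\tau)\sum_j\tau^jt(\pi_j^sX^{\wedge m}).
\]
Thus $\sum_a\gamma_a(t)\ge1/\sum_j\tau^j\dim\A_j>0$.
\end{proof}

\section{The applications and a computational template}

\subsection{Evaluating the limit}\label{twocell}

\begin{pro}\label{ring}
Let $R$ be a connective ring spectrum of finite type, whose homology is nonzero and of subexponential growth. Suppose that
\begin{itemize}
\item[\rm(i)] for some multiple $e$ of $d$, there is a map $\Sigma^{-e}X\to R$ whose image in homology generates the algebra $H_*R$;
\item[\rm(ii)] $R\wedge X$ is a wedge consisting of $v_i$ copies of $\Sigma^iR$ for each $i$.
\end{itemize}
Then, for each counting function $\nu$,
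\[
\gamma_a(\nu)=\frac1{P_R(\tau)}\sum_{j\equiv a\bmod d}\nu(\pi_jR)\,\tau^j.
\]
\end{pro}

\begin{proof}
By (i), $H_*R$ lies in degrees divisible by $d$. Fix $w$. A finite wedge of smash powers of $\Sigma^{-e}X$ maps to $R$, surjectively on homology through degree $w$. Passing to $w$-skeletons, we see from Lemma \ref{tight} that $\sk_wR$ is tight. So
\[
c(Z\wedge\sk_wR)=P_{\sk_wR}(\tau)\,c(Z)
\]
for every test spectrum $Z$. Apply (\ref{Pi}) to $R/\sk_wR$. For all $m$ we get
\[
\bigl|\Pi(Z\wedge X^{\wedge m}\wedge R)-\Pi(Z\wedge X^{\wedge m}\wedge\sk_wR)\bigr|\le P_{R/\sk_wR}(\tau)\bigl(\Pi(Z)+\Pi(\Sigma^{-1}Z)\bigr).
\]
By (ii), $\Pi(Z\wedge X^{\wedge m}\wedge R)=\chi(\tau)^m\,\Pi(Z\wedge R)=\Pi(Z\wedge R)$. Let $m\to\infty$ and then $w\to\infty$. We obtain $P_R(\tau)c(Z)=\Pi(Z\wedge R)$. Desuspending $Z$ gives $P_R(\tau)c_a(Z)=\Pi_a(Z\wedge R)$ for all $a$.

If the homology of $X$ has no $p$-torsion, then (i) shows that $H_*R$ is spanned by reductions of integral classes. So the homology of $R$ has no $p$-torsion either. If the homology of $X$ has $p$-torsion, then (ii) shows that $R$ is rationally trivial. This gives the formula for $t_\infty$. The other cases follow from (\ref{uct}), as in the proof of Theorem \ref{main}.
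\end{proof}

Let $f\in\pi_{n+k}(S^n)$ be as in the introduction. It determines a map $S^{k+1}\to BGL_1(\Sp)$, given by the stable class of $f$ if $k\ge1$, and by the $p$-local unit $1-\deg f$ if $k=0$. The Thom spectrum of this map is $\Sigma^{-n}C_f$. Extend the map to a loop map $\Omega S^{k+2}\to BGL_1(\Sp)$, and let $\Sp\dq f$ be its Thom spectrum. This is an associative ring spectrum \cite{Mah,AB}.

\begin{thm}\label{two}
For $X=C_f$ and each counting function $\nu$,
\[
\gamma_a(\nu)=(1-\tau^{k+1})\sum_{j\equiv a\bmod d}\nu(\pi_j(\Sp\dq f))\,\tau^j.
\]
\end{thm}

\begin{proof}
Let $R=\Sp\dq f$. The Thom isomorphism gives $H_*R=\Z/p[b]$, where $b$ has degree $k+1$ and comes from $\Sigma^{-n}C_f$. The unit of $R$ extends over $\Sigma^{-n}C_f$. So $f$ vanishes in $\pi_kR$, and $R\wedge C_f\simeq\Sigma^nR\vee\Sigma^{n+k+1}R$. Apply Proposition \ref{ring}.
\end{proof}

\subsection{Complexes with torsion in homology}

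\begin{thm}\label{torsion}
Suppose that $H_*(X;\Z_{(p)})$ has a summand $\Z/p^s$. Then the proportion of the cyclic summands of $\pi_N(\Sigma X)$ that have order at most $p^s$ tends to $1$.
\end{thm}

\begin{proof}
Here $d=1$, so $\gamma_0(t)>0$. Suppose that the summand lies in degree $i$. Then $\Sigma^i\Sp/p^s$ is a wedge summand of the window $(\Sigma^\infty X)^{[i,i+1]}$. Hence $\Sp/p^s$ is tight, that is,
\[
c(Z\wedge\Sp/p^s)=c(Z)+c(\Sigma Z).
\]
On the other hand, the long exact sequence for multiplication by $p^s$ gives
\[
|\pi_N(Y;Z\wedge\Sp/p^s)|\le|\pi_N(Y;Z)|+|\pi_N(Y;\Sigma Z)|-|p^s\pi_N(Y;Z)|.
\]
So $|p^s\pi_N(Y;Z)|=o(g(N))$, by Proposition \ref{limit}. Take $Z=\Sp/p^{s+1}$. Then $\pi_N(Y;Z)$ contains $\pi_NY/p^{s+1}$. The length of $p^s\pi_NY/p^{s+1}\pi_NY$ is the number of summands of $\pi_NY$ of order greater than $p^s$, including the infinite ones. So this number is $o(g(N))$.
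\end{proof}

\subsection{Summands of every order}
Let $L$ denote $K(1)$-localization. We use the following standard facts; see \cite[Section 4]{Bou}.
\begin{itemize}
\item[(a)] If $v$ is a $v_1$-self map of $\Sp/p^e$, then $\pi_*(\Sp/p^e\wedge LR)=v^{-1}\pi_*(\Sp/p^e\wedge R)$. This is the height one telescope theorem of Mahowald and Miller.
\item[(b)] For odd $p$, the spectrum $LR$ is the fiber of $\psi^\kappa-1$ on $(K\wedge R)^\wedge_p$, where $\kappa$ topologically generates $\Z_p^\times$. For $p=2$, it is the fiber of $\psi^3-1$ on $(KO\wedge R)^\wedge_2$.
\end{itemize}

\begin{lem}\label{ulm}
Let $R$ be a spectrum of finite type. If $\pi_*LR$ has a summand $\Z/p^r$, then so does $\pi_*R$.
\end{lem}

\begin{proof}
For a spectrum $A$, let $J_r(A)$ be the image of the reduction $\pi_*(\Sp/p^r\wedge A)\to\pi_*(\Sp/p\wedge A)$. Write $G=\pi_{*-1}A$, and let $G[p]$ be the kernel of $p$ on $G$. The universal coefficient sequence gives
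\[
J_r(A)/J_{r+1}(A)\cong(G[p]\cap p^{r-1}G)/(G[p]\cap p^rG).
\]
This quotient is nonzero if $G$ has a summand $\Z/p^r$. The converse holds when $G$ is finitely generated in each degree.

By \cite{HS}, we can choose $v_1$-self maps of the same degree on $\Sp/p^{r+1}$, $\Sp/p^r$ and $\Sp/p$ that commute with the reductions. Inverting them is exact. So by (a), $J_r(R)=J_{r+1}(R)$ implies $J_r(LR)=J_{r+1}(LR)$.
\end{proof}

\begin{lem}\label{newton}
Let $\lambda,\beta\in\Z_p$, with $\lambda\ne1$ and $\lambda\equiv1\bmod p$, or $\lambda\equiv1\bmod4$ if $p=2$. Suppose that $e=\operatorname{ord}_p\beta<\operatorname{ord}_p(\lambda-1)$. Let $\psi$ be the ring automorphism of $\Z_p[b]^\wedge_p$ with $\psi(b)=\lambda b+\beta$. Then the cokernel of $\psi-1$ has a summand $\Z/p^r$ for every $r\ge\max(e,1)$.
\end{lem}

\begin{proof}
Define $x_l$ for $l\in\Z$ by $x_0=0$ and $x_{l+1}=\lambda x_l+\beta$. The polynomials $h_i=\prod_{l=0}^{i-1}(b-x_l)$ form a basis of $\Z_p[b]$. Since $\psi(b-x_l)=\lambda(b-x_{l-1})$, we have for $i\ge1$
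\[
(\psi-1)h_i=\bigl(\lambda^i(b-x_{-1})-(b-x_{i-1})\bigr)h_{i-1}=\frac{\lambda^i-1}{\lambda-1}\bigl((\lambda-1)b+\beta\bigr)h_{i-1}.
\]
The factor $(\lambda-1)b+\beta$ is $p^e$ times a unit of the completed ring, independent of $i$. The factor $(\lambda^i-1)/(\lambda-1)$ has valuation $\operatorname{ord}_pi$. So the cokernel is that of a diagonal operator with entries $p^{e+\operatorname{ord}_pi}$ for $i\ge1$.
\end{proof}

\begin{thm}\label{allr}
Suppose that $p$ is odd and $k\ge1$, or that $p=2$ and $f$ is stably $\eta$. Then every $\Z/p^r$ has positive density in $\pi_*(\Sigma C_f)$. In particular, $\Sigma C_f$ is $\Z/p^r$-hyperbolic for every $r$.
\end{thm}

\begin{proof}
Let $R=\Sp\dq f$. By Theorem \ref{two} and Lemma \ref{ulm}, it suffices to find a summand $\Z/p^r$ in $\pi_*LR$.

\medskip\noindent\textbf{Case 1}: $p$ is odd and $f$ vanishes in $\pi_kL\Sp$. Then the loop map defining $R$ becomes null in $BGL_1(L\Sp)$. So $LR\simeq L\Sigma^\infty_+\Omega S^{k+2}$, which has $L\Sp$ as a retract. We have $\pi_{2(p-1)p^{r-1}-1}L\Sp\cong\Z/p^r$.

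\medskip\noindent\textbf{Case 2}: $p$ is odd and $f$ is nonzero in $\pi_kL\Sp$. Then $k=2j-1$ with $(p-1)\mid j$, and the $e$-invariant of $f$ is nonzero \cite{Ada}. The $p$-adic $K$-homology of $\Sigma^{-n}C_f$ has a basis $1,b$ with $\psi^\kappa b=\lambda b+\beta$, where $\lambda=\kappa^{-j}$. The class of $\beta$ modulo $\lambda-1$ represents the $e$-invariant. So $e=\operatorname{ord}_p\beta<\operatorname{ord}_p(\lambda-1)$.

The $p$-adic $K$-homology of $R$ is even, and it is $M=\Z_p[b]^\wedge_p$ in degree $0$. The operation $\psi^\kappa$ is multiplicative. By (b), $\pi_{2i-1}LR$ is the cokernel of $\kappa^i\psi^\kappa-1$ on $M$. For $r\ge e$, take $i=0$ and apply Lemma \ref{newton}. For $1\le r<e$, choose $i$ with $\operatorname{ord}_p(\kappa^i-1)=r$. Since $\psi^\kappa\equiv1\bmod p^e$, the operator is $p^r$ times an automorphism, and its cokernel is $M/p^r$.

\medskip\noindent\textbf{Case 3}: $p=2$ and $f$ is stably $\eta$. The complex $e$-invariant of $\eta$ is $1/2$. So $K_0R=\Z_{(2)}[b]$, where $b$ can be chosen such that $\psi^m(1+2b)=m^{-1}(1+2b)$ for odd $m$. In particular $\psi^{-1}b=-1-b$. The invariants of $\psi^{-1}$ form the polynomial ring on
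\[
y=b(b+1)=\bigl((1+2b)^2-1\bigr)/4.
\]
Since $\eta$ vanishes in $R$, Wood's cofiber sequence $\Sigma KO\xrightarrow{\eta}KO\to K$ shows that $KO_*R$ is a direct summand of $K_*R$. So $KO_*R$ is even. The summand $KO_0R$ lies in the invariants of $\psi^{-1}$ and contains twice each invariant. Hence $KO_0R=\Z_{(2)}[y]$. The inverse of $\psi^3$ sends $y$ to $9y+2$. By (b) and Lemma \ref{newton}, the group $\pi_{-1}LR$ has a summand $\Z/2^r$ for every $r\ge1$.
\end{proof}

\subsection{A computational template}

\begin{thm}\label{cp}
Let $X=\Sigma^s\CP^h$ with $s\ge0$ and $h\ge2$. Then
\[
\gamma_a(\nu)=\prod_{i=1}^{h-1}(1-\tau^{2i})\sum_{j\equiv a\bmod d}\nu(\pi_jX(h))\,\tau^j.
\]
\end{thm}

\begin{proof}
The ring spectrum $X(h)$ has homology $\Z/p[b_1,\dots,b_{h-1}]$, where $b_i$ has degree $2i$ and comes from the canonical map $\Sigma^{-2}\CP^h\to X(h)$. Also, $X(h)\wedge\CP^h\simeq\bigvee_{i=1}^h\Sigma^{2i}X(h)$. See \cite[Section 3]{Rav} and \cite[Section 1]{DHS} for these facts. Apply Proposition \ref{ring} with $e=s+2$.
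\end{proof}

We close with two examples at the prime $2$.

The space $\Sigma^3\CP^2$ is the one whose eighteenth homotopy group is computed in \cite{YLW}. Here $d=2$, and $\rho^2\approx1.3247$ is the real root of $x^3=x+1$. For each $r$,
\[
t_r\bigl(\pi_{N+1}(\Sigma^3\CP^2)\bigr)=\Bigl(2(1-\rho^{-2})\sum_{j\equiv N\bmod2}t_r(\pi_jX(2))\,\rho^{-j}+o(1)\Bigr)\frac{\rho^N}N.
\]
By Theorem \ref{allr}, the constant is positive for at least one parity of $N$.

For $\Sigma\RP^2$ we have $d=1$, and $\rho$ is the golden ratio. The homotopy groups of $\Sp\dq2$ are vector spaces over $\Z/2$. Hence
\[
\pi_{N+1}(\Sigma\RP^2)\cong(\Z/2)^{a_N}\oplus G_N,\qquad a_N\sim\Bigl(\sum_{j\ge0}\dim\pi_j(\Sp\dq2)\,\rho^{-j}\Bigr)\frac{\rho^{N-2}}N,
\]
where $G_N$ has $o(a_N)$ generators.

\end{document}
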